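# Gauge Symmetry Breaking Implies Off-Diagonal Long-Range Order for Generic Central Forces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bose–Einstein condensation is known to imply spontaneous breaking of gauge symmetry. We prove the converse, with condensation understood as off-diagonal long-range order, for the three-dimensional continuum Bose gas with a generic smooth, superstable, central pair potential. Density and coupling are arbitrary. Away from first-order transitions, the long-range order of the gauge-invariant Gibbs state equals the square of Bogoliubov's quasi-average. The main step is to show that the radial distribution function determines all rotation-averaged density matrices of the infinite system.

&nbsp;

There are two standard ways of saying that a Bose gas is condensed. Bogoliubov's [1] is to add $\lambda\sqrt V(a_0+a_0^*)$ to the Hamiltonian and ask whether $\langle a_0\rangle/\sqrt V$ survives when $\lambda\to0$ after the thermodynamic limit (TL). This quasi-average is the $c$-number on which his theory is built. The other, due to Penrose and Onsager [2], uses only the physical, gauge-invariant Hamiltonian and asks whether the one-particle density matrix has off-diagonal long-range order (ODLRO). It is usually taken for granted that the two give the same condensate.

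Lieb, Seiringer and Yngvason [3], sharpening work of Ginibre [4], proved that condensation at $\lambda=0$ forces a nonzero quasi-average; see also [5,7]. They posed the converse as an open problem [6]: could the condensate appear only once the artificial field is switched on? This is excluded in a mean-field scaling [8], and for dilute hard spheres at very low temperature, where a direct proof of condensation has recently appeared [9]. We know of no result for the standard Hamiltonian at arbitrary density and coupling.

This paper has three results.

1.) For every potential considered, the squared quasi-average is the largest amount of ODLRO found in any equilibrium state.

2.) For a generic central potential, the radial distribution function determines all reduced density matrices of an equilibrium state, averaged over rotations. Thus two coexisting phases cannot differ in their condensate and agree in their radial distribution function.

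3.) Consequently, for a generic central potential, the ODLRO at $\lambda=0$ *equals* the squared quasi-average wherever there is no first-order transition. This covers almost every temperature and chemical potential, and it includes ground states.

The problem in [6] was phrased in terms of the single mode $a_0$, and we fall short of that form of it. We obtain the whole condensate in an arbitrarily small neighborhood of zero momentum, but do not show that it occupies one mode. (In elongated boxes it need not, even for the ideal gas [10].) "Generic" is meant in the sense of Baire, so no individual potential is certified. Nor do we decide when the condensate is nonzero.

Generic uniqueness of equilibrium states is classical when arbitrary many-body interactions may be varied [11]. Varying a central pair potential controls only the radial distribution function, and item 2 closes this gap. It differs from Henderson's theorem [12], which recovers the potential and not the state. Our method is to add a weak, rapidly oscillating ripple to the potential and read the rest of the state from the response of the pair correlation. The idea that a large momentum transfer reveals the condensate comes from Hohenberg and Platzman [13].

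We work on a periodic cube of volume $V=L^3$, with $\hbar=2m=k_{\rm B}=1$ and

$$H=\int\psi^*(-\Delta-\mu)\psi+\tfrac12\iint v_L(x-y)\psi^*(x)\psi^*(y)\psi(y)\psi(x)+\lambda\int(\psi+\psi^*).\tag{1}$$

Here $\lambda$ is real and $v_L$ is the periodization of $v$. Fix $\alpha>3$. The potential $v$ is real, radial and smooth, and all the seminorms $\sup(1+|x|)^\alpha|\partial^\nu v|$ are finite. It may be partly attractive, but it is superstable: for some $c_0>0$, some $C_0$, and all finite configurations,

$$\sum_{i\ne j}v(x_i-x_j)\ge \sum_Q\,(c_0N_Q^2-C_0N_Q),\tag{2}$$

where $N_Q$ counts the particles in the unit lattice cube $Q$. These potentials form an open subset $\mathcal V$ of a Fréchet space. A property is *generic* if it holds on a countable intersection of dense open subsets of $\mathcal V$.

Let $p_L=TV^{-1}\ln{\rm Tr}\,e^{-H/T}$. We show below that its TL $p$ exists for all $T\ge0$. The squared quasi-average is

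$$\rho_{\rm qa}=\big(\tfrac12\partial_\lambda^+p\,|_{\lambda=0}\big)^2=\lim_{\lambda\downarrow0}\lim_{V\to\infty}V^{-1}|\langle a_0\rangle|^2,$$

where $\lambda$ runs through points at which $p$ is differentiable.

Extend the fields periodically to $\mathbb R^3$ and put $\rho(f)=\int_{\mathbb R^3}f\psi^*\psi$. For $X=(x_1,\dots,x_n)$ let

$$\Phi_n(X)=\psi(x_1)\cdots\psi(x_n),\qquad\gamma_n(X;Y)=\langle\Phi_n(Y)^*\Phi_n(X)\rangle,\qquad\rho_n(X)=\gamma_n(X;X).$$

An *equilibrium state* $\omega$ at $(T,\mu,v)$ is a locally uniform limit of all the $\gamma_n$ along Gibbs states with $L_j\to\infty$, $T_j>0$ and $(T_j,\mu_j,\lambda_j,v_j)\to(T,\mu,0,v)$. Both ordinary averages and quasi-averages of gauge-invariant observables arise in this way. The kernels are real and translation invariant. An *isotropic state* is the $O(3)$ average of an equilibrium state. The amount of ODLRO is

$$\sigma(\omega)=\lim_{\ell\to\infty}\ell^{-6}\int_{[0,\ell]^3}\int_{[0,\ell]^3}\gamma_1(x;y)\,dx\,dy.$$

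It is the mass of the momentum distribution at the origin, so rotations do not change it.

Finally, call $(T,\mu)$ *regular* if, at $\lambda=0$, the function $s\mapsto p(v+sw)$ is differentiable at $s=0$ for every radial $w\in C_c^\infty$. This is what we mean by absence of a first-order transition. The three results are as follows.

**Theorem 1.** *For all $v\in\mathcal V$, $T\ge0$ and $\mu\in\mathbb R$,*

$$\rho_{\rm qa}=\max\{\sigma(\omega):\omega\text{ is an equilibrium state at }(T,\mu,v)\}.\tag{3}$$

**Theorem 2.** *For generic $v\in\mathcal V$, and all $T\ge0$ and $\mu\in\mathbb R$, two isotropic states with the same $\rho_2$ have the same $\gamma_n$ for every $n$.*

**Theorem 3.** *For generic $v\in\mathcal V$, at every regular $(T,\mu)$ the isotropic state is unique, and every equilibrium state has $\sigma(\omega)=\rho_{\rm qa}$. In particular,*

$$\lim_{\varepsilon\to0}\lim_{V\to\infty}\frac1V\sum_{|\mathbf k|\le\varepsilon}\langle a_{\mathbf k}^*a_{\mathbf k}\rangle_{\lambda=0}=\rho_{\rm qa},\tag{4}$$

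*where $\varepsilon$ avoids a countable set. Almost every $(T,\mu)$ is regular, and so is $(0,\mu)$ for almost every $\mu$.*

&nbsp;

We begin with estimates on the local particle number, on high momenta, and on the current. Constants are uniform in $L\ge1$ and in bounded $T,\mu,\lambda$. They depend on $v$ only through (2) and finitely many seminorms. Write $(A,B)=\langle A^*B\rangle$ and $\|A\|^2=(A,A)$.

The energy–entropy inequality [14] says that $(A,[H,A])\ge T\|A\|^2\ln(\|A\|^2/\|A^*\|^2)$. Since $x\ln(x/y)\ge(1-s)x-e^{-s}y$, it gives

$$-{\rm Re}\,(A,[H,A])\le E\|A\|^2+Te^{-E/T}\|A^*\|^2\qquad(E\ge0).\tag{5}$$

The first estimate, of a type due to Park [15], is that for some $c>0$

$$\langle e^{cN_Q}\rangle\le C.\tag{6}$$

To prove it, let $g(x)=(1+|x|^2/s^4)^{-\alpha/2}$, with $s$ a large integer, and put $\mathcal N=\rho(g)$. Apply (2) to the periodically extended configuration in each lattice cube of side $s$. Multiply by $s^{-3}$ times the value of $g$ at the center, and sum. The pair $(i,j)$ receives the weight $g(x_i)$, up to a relative error $C\min\{1,(1+|x_i-x_j|)/s\}$. The total error is therefore at most

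$$\sum_{Q,Q'} g(Q)\,\mathcal E(Q-Q')(N_Q^2+N_{Q'}^2),$$

where $\mathcal E(Q)\le C(1+|Q|)^{-\alpha}$ and $\sum\mathcal E\to0$ as $s\to\infty$. Splitting the convolution at distance $(s^2+|Q|)/2$ shows that $\mathcal E*g\le C(\sum\mathcal E+s^{6-2\alpha})g$. For large fixed $s$ the error is absorbed by the term $c_0\sum g(Q)N_Q^2$, and hence

$$\sum_ig(x_i)\sum_{j\ne i}v(x_i-x_j)\ge c\,\mathcal N^2-C\mathcal N.\tag{7}$$

Omitting the interaction of a particle with its own periodic images only changes $C$.

Let $h^2$ be the periodization of $g$, let $G=e^{\epsilon\mathcal N}$, and put $A(x)=h(x)\psi(x)G$. Superstability makes all the following finite-volume expectations finite. Apply (5) to each Fourier coefficient $A_{\mathbf k}$, with $E=\mathbf k^2/2$, and sum. After normal ordering, the right side is at most

$$\tfrac12\int\|\nabla A\|^2+C\langle(1+\mathcal N)G^2\rangle.$$

For the left side we use $[H,\psi]=(\Delta+\mu-U)\psi-\lambda$, where $U(x)=\rho(v(x-\cdot))$. By (7) and $|\nabla h|\le Ch$, it is at least

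$$\int\|\nabla A\|^2+\langle(c\,\mathcal N^2-C\mathcal N-C)G^2\rangle-\tfrac12\langle[\mathcal NG,[H,G]]\rangle.$$

The kinetic part of the last term is $\nabla(\mathcal NG)\cdot\nabla G\le C\epsilon(1+\epsilon\mathcal N)\mathcal NG^2$. The expectation of its $\lambda$ part is at most $C\langle(1+\mathcal N)^{3/2}G^2\rangle$. For small $\epsilon$ we obtain $\langle\mathcal N^2G^2\rangle\le C\langle(1+\mathcal N)^{3/2}G^2\rangle$. Thus $\langle G^2\rangle\le C$, which proves (6). Translation invariance then gives $\|e^{cN_Q}\psi(x)\|\le C$ for every $x$, with a smaller $c$.

The second estimate is an elliptic bound. For an operator-valued function $A(X)$ on $\mathbb R^{3n}$, let $\|A\|_*^2$ be the supremum of $\int\|A(X)\|^2dX$ over unit cubes. Put $P=-i\nabla_X$ and $\mathcal DA=P^2A+[H,A]$. If the Fourier transform of $A$ is supported in $|P|\ge R$, with $R$ large, then

$$\|A\|_*\le CR^{-2}\|\mathcal DA\|_*+C\,\Upsilon e^{-cR^2}.\tag{8}$$

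Here $\Upsilon$ is a bound on the norms of the adjoints of $\hat A(\xi)=\int e^{-i\xi\cdot X}h(X)A(X)\,dX$. The function $h$ now runs over the translates of a Schwartz function that has Fourier support in the unit ball and does not vanish on a unit cube. In our applications $\Upsilon$ is at most a power of $R$, by (6).

Indeed, (5) with $E=\xi^2/2$ gives

$$\xi^4\|\hat A\|^2\le4\|\xi^2\hat A+[H,\hat A]\|^2+4\xi^2Te^{-\xi^2/2T}\Upsilon^2.$$

Integrate over $|\xi|\ge R-1$ and commute $P^2$ past $h$. This bounds $\|P^2A\|_*$ by $C(\|\mathcal DA\|_*+\|PA\|_*+\|A\|_*+\Upsilon e^{-cR^2})$. The support condition gives $R^2\|A\|_*+R\|PA\|_*\le C\|P^2A\|_*$, and (8) follows.

Let $\theta$ be smooth, radial and decreasing, with $\theta=1$ for $|\xi|\le\frac12$ and $\theta=0$ for $|\xi|\ge1$. Put $\Theta_R=\theta(P/R)$, $\psi_R=(1-\Theta_R)\psi$ and $s(R)=\|\psi_R(x)\|$. Hölder's inequality and (6) give $\|N_Q^j\psi_R\|\le C_{j,\eta}\,s(R)^{1-\eta}$ for every $\eta>0$. In $\mathcal D\psi=(\mu-U)\psi-\lambda$, split both $v$ and $\psi$ by means of $\Theta_{R/4}$. The product of the two low-frequency parts is annihilated by $1-\Theta_R$, so (8) yields

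$$s(R)\le C_\eta R^{-2}\big(s(R/4)^{1-\eta}+R^{-M}\big).$$

The constant involves only seminorms of $v$ of order at most $M$. Iteration gives $s(R)\le CR^{-M}$. The same Hölder bound gives $\|(1-\Theta_R)\Phi_n\|_*\le Cs(cR)^{1-\eta}$, and summing over dyadic $R$ we find

$$\|P^\nu\Phi_n\|_*\le C\qquad(|\nu|<M).\tag{9}$$

By Sobolev's inequality, all derivatives of the $\gamma_n$ are uniformly bounded. So equilibrium states exist, and the convergence holds with all derivatives. A diagonal argument gives the following compactness property: *if $(T_j,\mu_j,v_j)\to(T,\mu,v)$, any sequence of corresponding equilibrium states has a subsequence converging to an equilibrium state at $(T,\mu,v)$.* The same is true of isotropic states.

Expectations of polynomials in the fields are defined in the limit by normal ordering. The bounds on the moments of $N_Q$, and (5), pass to the limit and to the rotation average. Hence so do (8) and (9).

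We shall also need the following fact: *if $\hat v$ has compact support, the $\gamma_n$ of every equilibrium or isotropic state are entire functions.* Suppose $\hat v$ is supported in the ball of radius $R_0$. Let $\tilde s(R)$ be the analogue of $s(R)$ for a smooth cutoff that rises from 0 to 1 on $R\le|P|\le R+1$. The kernel of this cutoff has total mass at most $CR^2$. Use (8), and treat the events $|U|\le R^{3/2}$ and $|U|>R^{3/2}$ separately, the latter by (6). The result is

$$\tilde s(R)\le CR^{-1/2}\,\tilde s(R-R_0-1)+Ce^{-cR^{3/2}}.$$

(At finite volume there is a further error from $v_j-v$, which disappears in the limit.) Thus $\tilde s$ decays faster than any exponential. Therefore $\|P^\nu\Phi_n\|_*\le C_b\,b^{-|\nu|}|\nu|!$ for every $b$, which proves the claim. Such potentials are dense in $\mathcal V$, by mollification.

The third estimate excludes macroscopic flow. For $f\in C_c^\infty$ write $f^R(x)=R^{-3}f(x/R)$. For a real vector field $f$, let $\mathcal J$ be the second quantization of $P\cdot f^R+f^R\cdot P$. In every equilibrium or isotropic state,

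$$\|\mathcal J\|^2\le CR^{-3}.\tag{10}$$

To see this, take $\lambda\le0$ by a gauge transformation. The expansion of $e^{-H/T}$ in $\lambda$ then has positive Feynman–Kac kernels, so a vector potential can only lower the partition function. Let $E_a$ and $\pi_a$ be the energies and Gibbs weights. At second order in the vector potential we get

$$\sum_{a,b}|\mathcal J_{ab}|^2\,\frac{\pi_a-\pi_b}{E_b-E_a}\le2\langle\rho(|f^R|^2)\rangle\le CR^{-3}.$$

The double commutator $[\mathcal J,[H,\mathcal J]]$ consists of a second-order one-body operator, a pair potential and a $\lambda$ term, all quadratic in $f^R$. Its expectation is $O(R^{-3})+O(\lambda)$. As in [16], we combine the two bounds by means of $x\coth(x/2T)\le2T+1+x^2$, and obtain (10).

&nbsp;

We can now prove Theorem 1. Let $L\ge\ell^2$, and place $\lfloor L/\ell\rfloor^3$ disjoint cubes of side $\ell$ in the torus. In each cube take a translate $h_i$ of a smooth cutoff that equals 1 outside a boundary layer of width one. Choose it so that $h_0=(1-\sum h_i^2)^{1/2}$ also has bounded gradient. The Gibbs state $\Gamma$ has localizations $\Gamma_i$, with density matrices $h_i^{\otimes n}\gamma_nh_i^{\otimes n}$ [17]. They are the marginals of the image of $\Gamma$ under the second quantization of the isometry $f\mapsto(h_if)_i$. Subadditivity of entropy gives

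$$\mathcal S(\Gamma)\le\lfloor L/\ell\rfloor^3\mathcal S(\Gamma_1)+\mathcal S(\Gamma_0).$$

The kinetic energy and particle number of $\Gamma_0$ are $O(V/\ell)$. Comparison with the ideal gas gives $\mathcal S(\Gamma_0)\le CV(b/\ell+e^{-b})$ for every $b\ge1$. The same comparison shows that $\mathcal S(\Gamma)\le CV$.

Regard $\Gamma_1$ as a state on the torus of side $\ell$. By translation invariance and (9), its energy per volume differs from that of $\Gamma$ by $o(1)$ as $\ell\to\infty$. The variational principle therefore gives

$$p_\ell^{\,t}\ge p_L+t\,\ell^{-6}\iint h_1(x)h_1(y)\gamma_1(x;y)-o(1),\tag{11}$$

where $p_\ell^{\,t}$ is the pressure of $H-ta_0^*a_0$. For $t=0$ this proves that the TL exists. Our bounds make the $p_L$ locally uniformly Lipschitz in $(T,\mu,\lambda,v)$, so the convergence is locally uniform and extends to $T=0$. For $t>0$ and any equilibrium state, (11) gives $\liminf p_\ell^{\,t}\ge p+t\sigma(\omega)$ at $\lambda=0$.

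An upper bound comes from the $c$-number substitution. Let $H'_\mu(z)$ be obtained from $H$, at $\lambda=0$, by replacing $a_0$ with $z$. Put $\varphi=\int|v|$, $\mu'=\mu+2\varphi/V$ and $d^2z=\pi^{-1}dx\,dy$. The inequalities of [3], with the upper symbol $|z|^2-1$ of $a_0^*a_0$ included in the first, read

$${\rm Tr}\,e^{-(H-ta_0^*a_0)/T}\le e^{(|\mu|+\varphi/V)/T}\int d^2z\;e^{t|z|^2/T}\,{\rm Tr}\,e^{-H'_{\mu'}(z)/T},$$

$${\rm Tr}\,e^{-H'_{\mu'}(z)/T}\le\exp\big\{\big(Vp_L(\mu',\lambda)-2\lambda\sqrt V|z|\big)/T\big\}\qquad(\lambda\ge0).$$

Choose $\lambda=t'|z|/\sqrt V$ with $t<t'<\frac12$, and do the Gaussian integral. This gives $p_L^{\,t}\le\sup_\lambda[p_L(\mu',\lambda)-\lambda^2/t']+o(1)$, uniformly down to $T=0$. Only bounded $\lambda$ matter, because $p_L(\mu,\lambda)\le p_L(\mu+1,0)+\lambda^2$. Taking the TL and then $t'\downarrow t$, we get

$$t\,\sigma(\omega)\le\sup_{\lambda\ge0}\,[\,p(\lambda)-p(0)-\lambda^2/t\,].$$

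Since $p(\lambda)-p(0)=2\sqrt{\rho_{\rm qa}}\,\lambda+o(\lambda)$, the right side is $t\rho_{\rm qa}+o(t)$. Hence $\sigma(\omega)\le\rho_{\rm qa}$.

For the reverse inequality, let $\lambda_j\downarrow0$ and let $L_j\to\infty$ fast enough. By convexity, $\liminf|\langle\psi\rangle|^2\ge\rho_{\rm qa}$. The kernel $\gamma_1-|\langle\psi\rangle|^2$ is positive definite, so a limit state has $\sigma\ge\rho_{\rm qa}$. This proves (3).

&nbsp;

Theorem 2 takes more work, and we first explain how genericity enters. Fix a compact set of $(T,\mu)$, an $\varepsilon>0$, an integer $n_1$, and points $X_1,Y_1\in\mathbb R^{3n_1}$. Call two isotropic states a *bad pair* for $v$ if they belong to the same $(T,\mu)$ in this set, have the same $\rho_2$, and have values of $\gamma_{n_1}(X_1;Y_1)$ that differ by at least $\varepsilon$. By compactness, the potentials having a bad pair form a closed set. Countably many choices of the data suffice, so we need only show that this set has no interior. Suppose that it contains a nonempty open set $\mathcal U$.

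By a *reading* we mean a linear functional of the $\gamma_n$ that is continuous under the convergence used above. Examples are a derivative of $\gamma_n$ at a point, or its integral against a test function. Call a set of readings *admissible* if every $v\in\mathcal U$ has a bad pair that agrees on all of them. By compactness, the union of a chain of admissible sets is admissible. So there is a maximal admissible set $\mathcal K$. Any reading whose agreement follows from agreement on $\mathcal K$ belongs to $\mathcal K$, as do the values of $\rho_2$. We shall prove that

$$(P^\nu\gamma_n)(X;X)\in\mathcal K\quad\text{for all }n,\nu,X,\tag{12}$$

where $P$ acts on the first argument. For $v\in\mathcal U$ with $\hat v$ of compact support, the two states then coincide by analyticity. This is the desired contradiction.

New readings are obtained from radial ripples

$$w_k(x)=a\sum_e\chi_e(|x|)\big(e^{ik\phi_e(|x|)}+e^{-ik\phi_e(|x|)}\big),\qquad a=k^{-M}.\tag{13}$$

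The sum is finite, the functions $\chi_e\ge0$ and $\phi_e$ are real and in $C_c^\infty(0,\infty)$, and $k\to\infty$. The seminorms of $w_k$ of order $M$ are bounded, and those of lower order tend to zero. In particular, (9) holds for $v+w_k$ uniformly in $k$. We use the following criterion.

($*$) *Let a reading be given. Suppose that, for every $v\in\mathcal U$ and every large $M$, its values on the two members of a pair differ by $o(1)$ as $k\to\infty$, uniformly over the bad pairs for $v+w_k$ that agree on $\mathcal K$. Then the reading belongs to $\mathcal K$.*

Indeed, let $M\to\infty$ and choose $k=k(M)$ large. Then $v+w_k\to v$, so such pairs exist. A limit of them is a bad pair for $v$ that agrees on $\mathcal K$ and on the new reading. Maximality does the rest.

To apply ($*$) we need an expansion of the fields in $k$, valid in every isotropic state of $v+w_k$. We write $A=O(\epsilon)$ if $\|(1+N_Q)^sA\|_*\le C_s\epsilon$ for all $s$ and $Q$. A *bar* of type $e$ and sign $\pm$ between two points $y,y'$ is the function $\pm\phi_e(|y-y'|)$. A *term* is an expression

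$$\mathbf B(X)=\Big(\frac a{k^2}\Big)^jk^{-l}\int dZ\;\Phi(Z)^*\,(B\Phi)(X,Z),\qquad B=e^{ikS}\,b(X,Z,P/k).\tag{14}$$

Here $l\ge0$, $S$ is a sum of $j$ bars, $Z$ consists of at most $j+l$ points, and $P$ acts on $(X,Z)$. If $l=0$, every point of $Z$ lies on a bar. The symbol $b(X,Z,\xi)$ is smooth and independent of $k$ and of the state. It vanishes unless $|\xi|\le\delta$ and each bar has its length in the support of its $\chi_e$. The suprema of each of its derivatives over unit cubes in $Z$ are summable, uniformly in $X$. We claim that *for all $n$, $J$ and $\delta>0$,*

$$\Phi_n=\Theta_{\delta k}\Phi_n+(\text{finitely many terms with }j\ge1)+O(k^{-J}).\tag{15}$$

Two standard facts are used. First, operators like $B$, and integrations against $\Phi(Z)^*$ with summable coefficients, preserve the class $O(\epsilon)$. This follows from the rapid decay of their kernels and from

$$\Big\|\int_Q\psi^*(z)F(z)\,dz\Big\|^2\le\int_Q\|(N_Q+1)^{1/2}F(z)\|^2dz.$$

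Second, the composition $b'(Y,P/k)\,e^{ikS}b(Y,P/k)$ has an asymptotic expansion in powers of $1/k$ with the same phase $S$ [18]. Its leading symbol is $b'(Y,\xi+\nabla S)\,b(Y,\xi)$. All its symbols are supported in the intersection of the supports of these two factors.

We prove (15) by induction on $J$. The case $J=0$ is (6). The equation of motion is $\mathcal D\Phi_n=-\mathcal W_X\Phi$, where

$$\mathcal W_X\Phi=\Big(\sum_{i<i'}(v+w_k)(x_i-x_{i'})-\mu n\Big)\Phi_n+\sum_i\int(v+w_k)(x_i-z)\,\psi^*(z)\Phi_{n+1}(X,z)\,dz.$$

Commuting $H$ through (14), and omitting the prefactor, we get

$$\mathcal D\mathbf B=\int dZ\;\Phi(Z)^*\Big\{[P^2,B]\Phi+\mathcal W_ZB\Phi-B\,\mathcal W_{X,Z}\Phi\Big\}.\tag{16}$$

The leading symbol of $[P^2,B]$ is $k^2Db$, with

$$D=|\xi+\nabla S|^2-|\xi|^2.$$

Insert (15), at order $J$ and with $\delta/8$ in place of $\delta$, into $-\mathcal W_X\Phi$. The result is a sum of terms plus $O(k^{-J})$. For each of these terms, with symbol $c$, form the term with symbol $k^{-2}\vartheta c/D$. Here $\vartheta$ is a smooth nonnegative function of $\xi_X+\nabla_XS$, equal to 0 in the ball of radius $\delta/4$ and to 1 outside the ball of radius $\delta/3$. On the support, $D\ge3\delta^2/64$.

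Apply (16) to the new term. Its first part reproduces $\vartheta c$, up to terms smaller by a factor $1/k$. In the other two parts we insert (15) again, and obtain terms smaller by at least $k^{-2}$. Moreover, $\bar\Theta=1-\Theta_{\delta k}$, acting on $X$, annihilates the term with symbol $(1-\vartheta)c$ to all orders. Repeating this correction finitely often, we find a sum of terms $A$ with

$$\mathcal D\,\bar\Theta(\Phi_n-A)=O(k^{-J}).$$

No term of $A$ has $j=0$, because then $\vartheta c=0$. By (8), $\|\bar\Theta(\Phi_n-A)\|_*\le Ck^{-J-2}$. This field is also $O(1)$, so Hölder's inequality makes it $O(k^{-J-1})$. Expanding $\bar\Theta A$ into terms completes the induction.

For an $n$-particle operator $C$ write $\langle C\rangle=\int(\Phi_n,C\Phi_n)\,dX$. A *probe* is an operator $C=e^{ikS_0}c(X,P/k)$, where $S_0$ is smooth and $c$ is a polynomial in $\xi$ with coefficients in $C_c^\infty$. For large $M$, (15) gives a finite expansion

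$$\langle C\rangle=\sum\Big(\frac a{k^2}\Big)^jk^{-l}\big\langle e^{ik(S_0+S)}c'(Y,P/k)\big\rangle+O(k^{-J}).\tag{17}$$

Here $S$ is a sum of $j$ bars, and $Y$ consists of $X$ and at most $j+l$ further points. The symbols are as in (14), and in addition

$$c'=0\quad\text{unless}\quad|\nabla(S_0+S)|\le2\delta.\tag{18}$$

To see this, insert (15) for both factors $\Phi_n$. Derivatives of the remainder are controlled by interpolation with (9). After normal ordering, each product of two terms is again an expectation of the form in (17), possibly without property (18). If both factors were $\Theta_{\delta k}\Phi$, the symbol is supported where $|\xi|\le\delta$ and $|\xi+\nabla(S_0+S)|\le\delta$, so (18) holds. Every other product has gained a factor $a/k^2$, and for it we repeat the insertion. This stops after finitely many rounds, since $J$ is fixed.

Condition (18) has a mechanical meaning. If the gradient of each phase is regarded as a force, only frameworks of bars that are nearly in equilibrium with the probe contribute.

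&nbsp;

We use this to recover the functions $\rho_N$. A *frame* is a configuration $X^*$ of $N$ points, of which the first $n$ are called probe points, together with a load $F\in\mathbb R^{3n}$ on the probe points and $j_0$ bars. The bars have different types $e$, with lengths $\ell_e$ and tensions $\kappa_e\neq0$. A bar of type $e$ and sign $\pm$ joins points $y,y'$ at distance $\ell_e$ and exerts the force $\pm\kappa_e\nabla|y-y'|$. We require four properties.

(a) With all signs $+$, the load and the forces add up to zero.

(b) Any equilibrium with the same probe points and load, made of at most $j_0$ bars of these types, is an isometric image of the one in (a). In this comparison, types may be repeated and different particles may sit at the same place.

(c) If a set of bars of the frame touches a set $I$ of its points that contains the probe points, the force it exerts on $I$ is not zero.

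(d) A displacement that fixes the probe points, and fixes the bar lengths to first order, is an infinitesimal isometry.

We claim that *if the values of $\rho_n$ belong to $\mathcal K$, then so does $\rho_N(X^*)$.* Let $X_0$ denote the probe points. In (13) take $\phi_e(r)=\kappa_e(r-\ell_e)+\Lambda(r-\ell_e)^2$ near $\ell_e$, and use the probe

$$C=f(X)e^{ikS_0},\qquad S_0=F\cdot(X-X_0)+\Lambda|X-X_0|^2,$$

where $f\ge0$ and $f(X_0)=\chi_e(\ell_e)=1$.

The equilibria in (b) form a compact manifold $\mathcal O$, on which $S_0+S$ vanishes together with its gradient. By (d), the normal Hessian is positive definite for large $\Lambda$. Let $d_0$ be the codimension of $\mathcal O$. Fix $\Lambda$, and then take $\delta$ and the supports of $f$ and the $\chi_e$ small. By (18), (b) and compactness, all terms in (17) with $j<j_0$ vanish. Those with $j=j_0$ have the bars of the frame and are supported near $\mathcal O$.

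Now apply the stationary phase formula [18], with $M$ and then $J$ large. Terms with $j>j_0$ or $l>d_0/2$ are negligible because of their prefactors. The other terms involve a number of particles that is bounded independently of $M$, so (9) bounds as many derivatives of their amplitudes as we need. By isotropy, $\rho_N$ is constant on $\mathcal O$. Therefore

$$\langle C\rangle=(a/k^2)^{j_0}k^{-d_0/2}\big(c_*\,\rho_N(X^*)+o(1)\big)\tag{19}$$

uniformly in the state. The constant $c_*$ is $e^{i\pi d_0/4}$ times a sum of integrals, against positive measures on $\mathcal O$, of the symbols with $l=0$ at $\xi=0$.

We must check that $c_*\ne0$. By construction, each such symbol is a product of nonnegative cutoffs and of one factor $-1/D<0$ for each bar. The only exception is that each use of the last part of (16) brings an extra minus sign. But such a use contributes zero. There a symbol $b$, acting on a set $I$ that contains the probe points, is evaluated at plus or minus the force exerted on $I$ by some bars of the frame. One of these bars was supplied by $\mathcal W_I$ and so touches $I$. By (c) the force is nonzero, and $b$ vanishes there if $\delta$ is small.

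Thus all contributions have the sign $(-1)^{j_0}$. One of them is nonzero: take $\Theta_{\delta k}\Phi$ in the left factor, and in the right factor introduce the bars one at a time through $-\mathcal W\Phi$, each touching a point already present. By (c), all the cutoffs then equal 1. So $c_*\ne0$. Since $\langle C\rangle$ depends only on $\rho_n$, the claim follows from (19) and ($*$).

It remains to find frames. The first has $n=2$ and $N=5$, and the argument for it is in the spirit of unlabeled rigidity theory [19]. Take $u_1,\dots,u_5$ generic subject to $\sum u_i=0$; in particular, they satisfy no other rational linear relation. Take five points that span $\mathbb R^3$ affinely and are generic subject to $\sum u_ix_i=0$. Such configurations are dense in $\mathbb R^{15}$. Give the ten pairs the tensions

$$\kappa_{ij}=u_iu_j\ell_{ij},\qquad\ell_{ij}=|x_i-x_j|.$$

They are in equilibrium, since $\sum_ju_iu_j(x_i-x_j)=0$. The force of the pair $12$ is the load, and the other nine pairs are the bars.

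Properties (a) and (d) are clear. For (c), note that any three bars at a point have independent directions. So a set of bars that touches $x_1$ or $x_2$ exerts a force there. Any other set lies in the triangle $345$, and exerts a force at every point it touches.

For (b), count the load as a bar of type $12$, and let $n_{ij}$ be the signed number of bars of type $ij$. Pairing the forces with a dilation gives

$$\sum_{i<j}n_{ij}u_iu_j\ell_{ij}^2=0.\tag{20}$$

For fixed $u$, the allowed configurations are affine images of one another. So the vectors $(\ell_{ij}^2)$ fill an open subset of a six-dimensional subspace of $\mathbb R^{10}$, and by genericity (20) holds on that whole subspace. The identity

$$\sum_{i<j}(y_i+y_j)u_iu_j\ell_{ij}^2=\Big(\sum_iy_iu_i\Big)\Big(\sum_ju_j|x_j|^2\Big)$$

exhibits four independent linear relations on it, hence all of them. Thus $n_{ij}=y_i+y_j$ with $\sum y_iu_i=0$. The $y_i$ are rational, so they are all equal, and $n_{ij}=n_{12}=1$. Since there are at most ten bars, each type occurs exactly once, with sign $+$.

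The $\ell_{ij}$ are distinct, so no two bars join the same two particles. The $|\kappa_{ij}|$ are distinct, so a particle that lies on a bar lies on at least three. Hence there are at most six such particles.

Consider the Laplacian of their graph, with weight $u_iu_j$ on the bar of type $ij$. By equilibrium, its kernel contains the three coordinate functions as well as the constants. If the kernel had dimension at most three, $(\ell_{ij}^2)$ would lie in a subspace of dimension at most three that depends only on $u$ and the graph. Genericity excludes this, since there are finitely many graphs. So the Laplacian has rank at most two. As $u$ was generic, this is true for every $u$ with $\sum u_i=0$.

Take $u$ with exactly three nonzero entries. Three bars without a cycle would give rank three, so the types $ij$, $jm$, $mi$ always form a triangle. The four types containing $i$ then meet pairwise, and so share one particle. These five particles are distinct, because the three sides of a triangle have no common point. The graph is therefore the original one, with the same ten distances. This proves (b), and by continuity all values of $\rho_5$ belong to $\mathcal K$.

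The step from $n\ge5$ to $n+1$ is easier. Take generic points $x_1,\dots,x_n,z$. Join $z$ to $x_1,\dots,x_4$, with tensions that balance at $z$, and let the load cancel the forces on the $x_i$. Properties (a), (c) and (d) are clear. For (b), the lengths forbid a bar between two probe points. So each of $x_1,\dots,x_4$ carries exactly one bar, whose type and line are fixed by the load. Any three of the four directions are independent, so the other ends must be a single particle, located at $z$.

Thus the values of $\rho_n$ belong to $\mathcal K$ for all $n\ge5$. For smaller $n$, and again later, we need to remove distant particles. Fix $\zeta\in C_c^\infty$ with $\zeta\ge0$, $\zeta(0)>0$ and $\int\zeta=1$, and put $\varrho=\rho(\zeta^R)$. Let $\hat B$ be the second quantization of a differential operator with coefficients in $C_c^\infty$. We claim that

$$\lim_{R\to\infty}(\omega-\omega')(\hat B\varrho^{\,j})=0\ \text{ for all }j\ge j_1\quad\Longrightarrow\quad\omega(\hat B)=\omega'(\hat B).\tag{21}$$

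Polynomials times $e^{-ct/2}$ are dense in $C_0[0,\infty)$. So for $\eta>0$ there is a polynomial $\Pi$, divisible by $t^{j_1}$, with $|1-\Pi(t)|\le\mathbf 1_{t\le\eta}+\eta e^{ct}$ for $t\ge0$. Also, $\hat B$ vanishes unless a certain bounded region contains a particle. At finite volume, for small $c$, the Schwarz inequality and (6) give

$$|\langle\hat B(1-\Pi(\varrho))\rangle|\le C\eta+C\,{\rm Prob}(\text{the region is occupied and }\varrho\le\eta)^{1/2}.$$

In this event, the region contains a particle with at most $C\eta R^3$ particles within distance $cR$. A cube of side $cR/2$ holds at most $C\eta R^3$ such particles. By translation invariance the probability is at most $C\eta$. Taking the TL, then $R\to\infty$, and then $\eta\to0$ proves (21).

Normal ordering $\hat B\varrho^{\,j}$ costs only $O(R^{-3})$. So (21) gives (12) for $\nu=0$ and all $n$.

&nbsp;

We turn to the momenta, and prove (12) by induction on $r=|\nu|$. For odd $r$ there is nothing to do. Since $\gamma_n$ is real and symmetric, $\partial_X^\nu\gamma_n=\partial_Y^\nu\gamma_n$ on the diagonal. Writing $\partial_Y=(\partial_X+\partial_Y)-\partial_X$ then expresses $2\partial_X^\nu\gamma_n$ through derivatives, along the diagonal, of readings of lower order.

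Let $r$ be even and $n\ge3$. On configurations of distinct points, consider polynomials $q(X,\xi)$ that are homogeneous of degree $r$ in $\xi$ and smooth in $X$. Call $q$ *known* if $(q(X,P)\gamma_n)(X;X)\in\mathcal K$ for all such $X$. For any pair $i,j$, let $m=\nabla|x_i-x_j|\in\mathbb R^{3n}$. Then $|m|^2=2$, and $\mathsf R_m\xi=\xi-(m\cdot\xi)m$ is a reflection. We claim that

$$(m\cdot\xi)^r\text{ is known, and if }q\text{ is known, so is }q\circ\mathsf R_m.\tag{22}$$

Use the probe $e^{ik|x_i-x_j|}f(X)q(X,P/k)$, where $q$ is either 1 or known. Its expectations in the two states agree. In (13) use a single ripple, with $\phi(s)=s$ on the support of $\chi$, and with $\chi(|x_i-x_j|)=1$ on the support of $f$. Take $\delta=\frac14$.

By (18), no term without bars survives in (17). A term with one bar survives only if that bar joins $x_i$ to $x_j$ and cancels the phase of the probe. For $l=0$, the bar comes from the left or from the right factor $\Phi_n$, and the total symbol near $\xi=0$ is

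$$-f(X)\left[\frac{q(X,\xi)}{2+2m\cdot\xi}+\frac{q(X,\xi-m)}{2-2m\cdot\xi}\right].\tag{23}$$

Expand all one-bar symbols at $\xi=0$ to order $r$. By (9), the error is $O(ak^{-r-3})$ for large $M$, and the terms with more bars are no larger. By the induction hypothesis, monomials of degree less than $r$ give the same result in the two states. So only the degree-$r$ part of (23) contributes to their difference at order $ak^{-r-2}$. For $q=1$ this part is $-f(m\cdot\xi)^r$. For $q$ of degree $r$ it is $-\frac12f\,(q+q\circ\mathsf R_m)$. Criterion ($*$) now gives (22).

The map $\mathsf R_m$ is an elastic collision of the two particles, and, much as in Kac's model [20], these collisions generate enough rotations. Fix a generic $X$. Let $W$ be the span of the vectors $m$, and let $\mathfrak g$ be the Lie algebra of the closed group that the reflections generate. The angle between $m_{12}$ and $m_{13}$ is an irrational multiple of $\pi$, so $\mathfrak g$ contains the rotations of their plane.

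Suppose that $\mathfrak g\supset\mathfrak{so}(W')$, where $W'\ne W$ is spanned by some of the $m$ and has dimension at least two. Since pairs sharing a particle give nonorthogonal vectors, some $m$ is neither in $W'$ nor orthogonal to it. Then $W'$ and $\mathsf R_mW'$ are different hyperplanes in $W'+\mathbb Rm$. Because $\mathfrak{so}(s)$ is a maximal subalgebra of $\mathfrak{so}(s+1)$, it follows that $\mathfrak g\supset\mathfrak{so}(W'+\mathbb Rm)$. By induction, $\mathfrak g=\mathfrak{so}(W)$.

By (22), the two states therefore agree at $X$ on $(y\cdot P)^r$ for every $y\in W$. By polarization, they agree on every product of $r$ factors $m\cdot P$. By continuity, this holds wherever these factors are defined.

The last step is to remove the restriction to $W$ by means of distant particles. Let $n\ge1$, and let $B=f(X)\prod_{s=1}^r(e_s\cdot P_{i_s})$, with $f\in C_c^\infty$ and arbitrary $e_s\in\mathbb R^3$. Choose $\zeta_s\in C_c^\infty(\mathbb R^3\setminus0)$ with $\int\zeta_s(z)\,\hat z\,dz=e_s$, where $\hat z=z/|z|$. For $j\ge r$, the two states agree on the $(n+j)$-particle operator with symbol

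$$f(X)\prod_{s\le r}\zeta_s^R(z_s)\,\frac{z_s-x_{i_s}}{|z_s-x_{i_s}|}\cdot(\xi_{i_s}-\xi_{z_s})\prod_{r<s\le j}\zeta^R(z_s).$$

As $R\to\infty$, the unit vectors may be replaced by $\hat z_s$. The expectation then becomes that of a product of second-quantized operators, with error $O(1/R)$. By (10), every term containing some $\xi_{z_s}$ tends to zero.

In the remaining term, $\rho((\zeta_s\hat z)^R)$ may be replaced by $e_s\varrho$. Indeed, by Bochner's theorem $\|\rho(\phi^R)\|^2$ is the integral of $|\hat\phi(R\,\cdot)|^2$ against a tempered measure, and this tends to zero whenever $\int\phi=0$. Thus $(\omega-\omega')(\hat B\varrho^{\,j})\to0$, and (21) applies. This completes the induction, and with it the proof of Theorem 2.

&nbsp;

Theorem 3 now follows from convexity. Let $\omega$ be an equilibrium state and let $w\in C_c^\infty$ be radial. The Peierls–Bogoliubov inequality and the local uniform convergence of the pressure give

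$$p(v+sw)\ge p(v)-\tfrac s2\int w(x)\rho_2(0,x)\,dx$$

for small $s$ of either sign. At a regular point, all isotropic states therefore have the same $\rho_2$. For generic $v$ they coincide, by Theorem 2. Hence all equilibrium states have the same $\sigma$, which is $\rho_{\rm qa}$ by Theorem 1. They also have the same distribution of $|\mathbf k|$. So at $\lambda=0$ this distribution converges along the full sequence $V\to\infty$, and its mass at zero is $\rho_{\rm qa}$. This is (4).

It remains to show that regular points have full measure. Since $p$ is locally Lipschitz in $v$, countably many $w$ suffice to test regularity. For each of them, the jump of the derivative,

$$\inf_{s>0}\,s^{-1}\big[p(v+sw)+p(v-sw)-2p(v)\big],$$

with the infimum over small $s$, is upper semicontinuous in $(T,\mu,v)$. Let $\mathfrak m$ be area measure plus length measure on the line $T=0$, restricted to a compact set of $(T,\mu)$. The $\mathfrak m$-measure of the set where the jump is at least $\varepsilon$ is then an upper semicontinuous function of $v$.

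For fixed $(T,\mu)$, the convex function $s\mapsto p(v+sw)$ has only countably many corners. By Fubini's theorem, the measure just defined vanishes at $v+sw$ for almost every small $s$. It therefore vanishes on a dense set of potentials, and by semicontinuity it vanishes generically. A countable intersection over $w$, $\varepsilon$ and the compact sets finishes the proof.

&nbsp;

[1] N. N. Bogoliubov, J. Phys. (USSR) **11**, 23 (1947); *Lectures on Quantum Statistics*, Vol. 2: *Quasi-Averages* (Gordon and Breach, 1970).

[2] O. Penrose and L. Onsager, Phys. Rev. **104**, 576 (1956); C. N. Yang, Rev. Mod. Phys. **34**, 694 (1962).

[3] E. H. Lieb, R. Seiringer and J. Yngvason, Phys. Rev. Lett. **94**, 080401 (2005).

[4] J. Ginibre, Commun. Math. Phys. **8**, 26 (1968).

[5] A. Sütő, Phys. Rev. Lett. **94**, 080402 (2005).

[6] E. H. Lieb, R. Seiringer and J. Yngvason, Rep. Math. Phys. **59**, 389 (2007), math-ph/0610034.

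[7] M. Fannes, J. V. Pulé and A. Verbeure, Helv. Phys. Acta **55**, 391 (1982).

[8] A. Deuchert, P. T. Nam and M. Napiórkowski, arXiv:2501.19402.

[9] OpenAI, *Ground-state condensation in the dilute hard-sphere gas* and *Bose–Einstein condensation at positive temperature in the dilute hard-sphere gas*, preprints, github.com/openai/math (2026).

[10] M. van den Berg, J. T. Lewis and J. V. Pulé, Helv. Phys. Acta **59**, 1271 (1986); W. F. Wreszinski and V. A. Zagrebnov, arXiv:1607.03024.

[11] G. Gallavotti and S. Miracle-Solé, Commun. Math. Phys. **5**, 317 (1967); R. B. Israel, *Convexity in the Theory of Lattice Gases* (Princeton, 1979).

[12] R. L. Henderson, Phys. Lett. A **49**, 197 (1974); F. Frommer, M. Hanke and S. Jansen, arXiv:1903.03317.

[13] P. C. Hohenberg and P. M. Platzman, Phys. Rev. **152**, 198 (1966).

[14] O. Bratteli and D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2* (Springer, 1997), Sect. 5.3.1.

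[15] Y. M. Park, Commun. Math. Phys. **94**, 1 (1984).

[16] F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978).

[17] M. Lewin, J. Funct. Anal. **260**, 3535 (2011).

[18] L. Hörmander, *The Analysis of Linear Partial Differential Operators I* (Springer, 1990), Sect. 7.7; M. Zworski, *Semiclassical Analysis* (AMS, 2012).

[19] S. J. Gortler, L. Theran and D. P. Thurston, Forum Math. Sigma **7**, e21 (2019); H. Whitney, Amer. J. Math. **54**, 150 (1932).

[20] M. Kac, in *Proc. Third Berkeley Symposium on Mathematical Statistics and Probability*, Vol. 3 (1956), p. 171.
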